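\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6.5in,9in}]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{construction}{Construction}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\bq}{\mathbf q}

\title{Convex polygons determining few distances lie on few concentric circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the planar sets which determine few distances and contain a large convex polygon. For some absolute constant $c>0$ and all large $n$, if a set of $n$ points has $n^{1-c}$ points in convex position and determines $D\le n^{1+c}$ distances, then it is covered by fewer than $4D/n$ concentric circles together with their centre. The method also gives two extremal results for convex $n$-gons with $n$ large.
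\begin{itemize}
\item The sum of the squares of the multiplicities of the distances is maximised by the regular $n$-gon, and by no other polygon. This proves a conjecture of Erd\H{o}s and Fishburn.
\item A convex $n$-gon with fewer than $3n/4-O(1)$ distances is obtained from a regular polygon by deleting vertices. The constant $3/4$ is best possible.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

Let $P\subset\R^2$ be a set of $n$ points. For $u>0$, let $f(u)$ be the number of unordered pairs of points of $P$ at distance $u$, and write
\[
D(P):=|\{u: f(u)>0\}|,\qquad E(P):=\sum_{u>0}f(u)^2 .
\]
We say that $P$ is \emph{in convex position}, or is a \emph{convex $n$-gon}, if every point of $P$ is an extreme point of its convex hull. In particular, no three of its points are collinear. Altman \cite{Al} confirmed a conjecture of Erd\H{o}s \cite{Er} by showing that a convex $n$-gon has $D(P)\ge\lfloor n/2\rfloor$. Two families of examples show how linear growth can arise.\footnote{The constants implied by $O(\cdot)$, $\ll$ and $\gg$ are absolute. So are $c$ and $C$, whose values may differ from one statement to another.}
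\begin{itemize}
\item Points of a circle whose arguments form an arithmetic progression determine fewer than $n$ distances.
\item A union of $s$ concentric regular $(n/s)$-gons determines $O(sn)$ distances. For suitable radii and rotations, this union is in convex position.
\end{itemize}
Our main result says that concentric circles are the only source of such examples. It needs only a part of $P$ to be in convex position.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that the following holds for $n$ sufficiently large. Let $P\subset\R^2$ be a set of $n$ points, at least $n^{1-c}$ of which are in convex position, and suppose that $D:=D(P)\le n^{1+c}$. Then there is a point $z$ such that $P\setminus\{z\}$ is covered by $s$ circles centred at $z$, where $s<4D/n$. More precisely,
\begin{equation}\label{eq:main}
D\ \ge\ \frac{(s+1)n}{4}-\Big(2+\frac Dn\Big)^{C}.
\end{equation}
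\end{theorem}

For every $s$, the inequality \eqref{eq:main} is sharp apart from its last term; see Section \ref{sec:constr}.

To our knowledge, the structure of convex polygons with few distances was previously understood only at, or next to, the minimum in Altman's theorem. More is known when $P$ is assumed to lie on an algebraic curve of bounded degree: Pach and de Zeeuw \cite{PZ} proved that $D(P)\gg n^{4/3}$ unless the curve contains a line or a circle. Sheffer, Zahl and de Zeeuw \cite{SZZ} showed that a set with $o(n)$ distances has no very rich line or circle. Theorem \ref{thm:main} gives a statement of the latter kind for all strictly convex curves at once, since it shows that a set with fewer than $n/2-O(1)$ distances has no $n^{1-c}$ points in convex position.

Erd\H{o}s asked whether $n$ points with no three on a line and no four on a circle must determine a superlinear number of distances; see \cite{EFPR}. We do not settle this, but Theorem \ref{thm:main} gives the bound $n^{1+c}$ whenever $n^{1-c}$ of the points are in convex position.

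There is a parallel theory for angles. Konyagin, Passant and Rudnev \cite{KPR} showed that a convex polygon with few angles is inscribed in a circle. Bhowmick, Roche-Newton and Warren \cite{BRW} recently treated arbitrary point sets, by combining the weak polynomial Freiman--Ruzsa theorem with the subspace theorem. We apply their method to distances.

\subsection{A conjecture of Erd\H{o}s and Fishburn}

The regular $n$-gon $R_n$ satisfies
\begin{equation}\label{eq:reg}
E(R_n)=\begin{cases} n\binom n2 & \text{if $n$ is odd},\\[2pt] n\binom n2-\frac{n^2}{4} & \text{if $n$ is even}.\end{cases}
\end{equation}
Erd\H{o}s conjectured that $E(P)\ll n^3$ for every convex $n$-gon. This is known, and the argument of Lefmann and Thiele \cite{LT} gives $E(P)\le\frac34n^3$. Erd\H{o}s and Fishburn made the stronger conjecture that, for large $n$, the maximum is attained by $R_n$; see \cite{EF1} and \cite[Problem 94]{Bl}. As far as we know, even the asymptotic form $E(P)\le(\frac12+o(1))n^3$ was open. We prove the conjecture and show that the extremiser is unique.

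\begin{theorem}\label{thm:energy}
If $n$ is sufficiently large, then every convex $n$-gon $P$ satisfies $E(P)\le E(R_n)$, with equality only if $P$ is regular.
\end{theorem}

The polygons with exactly $\lfloor n/2\rfloor$ distances were found by Altman \cite{Al} for odd $n$, and by Fishburn \cite{Fi} for even $n$. Erd\H{o}s and Fishburn \cite{EF2} found the convex nonagons with five distances. Apart from a few small cases, all of these are subsets of regular polygons, which raises the question of how far above $n/2$ this persists. We answer it up to an additive constant.

\begin{theorem}\label{thm:few}
There is an absolute constant $C$ such that, for $n$ sufficiently large, every convex $n$-gon $P$ with $D(P)<3n/4-C$ is a subset of a regular $N$-gon with $\lfloor N/2\rfloor=D(P)$.
\end{theorem}

For instance, if $n$ is large and odd, then a convex $n$-gon with $(n+1)/2$ distances is $R_{n+1}$ with one vertex removed or $R_{n+2}$ with two vertices removed.

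\subsection{A sketch of the proof of Theorem \ref{thm:main}}

Angles at a fixed point form a ratio set on the unit circle, and this is the starting point of \cite{BRW}. Distances have no such structure in general, so we must first find a circle.

Suppose that a convex $n$-gon has about $n$ distances. Convexity provides two long arcs $I$ and $J$ such that the distance from each $p\in I$ is monotone along $J$. The distances from $p$ to three neighbouring vertices of $J$ are then typically neighbours in the ordered list of all distances. So about $n^2$ choices of a point and a triple give only about $n$ vectors of distances. The resulting coincidences produce about $n$ rigid motions, each mapping many vertices to vertices, and from these we extract a rich circle.

Chord lengths on this circle correspond to ratios of directions, so these directions have small multiplicative doubling. By the weak polynomial Freiman--Ruzsa theorem, many of them lie in a subgroup $\Gamma\le\C^*$ of low rank. The directions of the points on any concentric circle then lie in few cosets of $\Gamma$. A distance which is realised by two different pairs of circles gives a solution of a linear equation in these cosets, and the subspace theorem shows that there are very few solutions. Different pairs of circles therefore contribute almost disjoint sets of distances, and adding up gives \eqref{eq:main}.

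\smallskip
\noindent\emph{Notation.} We identify $\R^2$ with $\C$ and write $\T$ for the unit circle. In a proof with a parameter $K\ge2$ (or $L\ge 2$), we write $X\lesssim Y$ for $X\le K^{O(1)}Y$. A hypothesis $n\ge K^C$, with $C$ large, ensures that a quantity which is $\gtrsim n$ exceeds one which is $\lesssim1$. We use this without comment.

\section{Some pre-processing via convexity}

We begin with three known facts.

\begin{lemma}\label{lem:basic}
Let $P$ be a convex $n$-gon. Then
\begin{enumerate}
\item $E(P)\le\frac34n^3$;
\item each non-zero vector is the difference of at most two ordered pairs of points of $P$;
\item $f(u)\ll n\log n$ for every $u>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (3) is a theorem of F\"uredi \cite{Fu}. For (1), which is from \cite{LT}, let $d_u(p)$ be the number of points of $P$ at distance $u$ from $p$. A perpendicular bisector contains at most two points of $P$, so $\sum_{p,u}\binom{d_u(p)}2\le2\binom n2$. Hence $\sum_{p,u}d_u(p)^2\le3n^2$, and $4f(u)^2\le n\sum_pd_u(p)^2$ by Cauchy--Schwarz.

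For (2), three chords $[a_i,a_i+v]$ would lie on three distinct parallel lines, say with $i=2$ in the middle. The middle line meets the parallelogram spanned by the outer chords in a segment of length $|v|$, which must be the middle chord. Then $a_1,a_2,a_3$ are collinear, which is impossible.
\end{proof}

An \emph{arc} is a set of at least two consecutive vertices, listed anticlockwise. For disjoint arcs $I$ and $J$, we say that $J$ is \emph{monotone from} $I$ if, for every $p\in I$, the distance $|p-q|$ is strictly monotone as $q$ runs along $J$.

\begin{lemma}\label{lem:monotone}
Partition a convex polygon into $B$ arcs. For all but at most $3B$ unordered pairs of distinct arcs, one of the two arcs is monotone from the other.
\end{lemma}

\begin{proof}
For an edge $e$ running anticlockwise from $x$ to $x^+$, define the affine function
\[
\lambda_e(w):=|w-x|^2-|w-x^+|^2 .
\]
Its zero set meets the boundary of the polygon in the midpoint of $e$ and in one other point. So as $w$ runs anticlockwise through the vertices from $x^+$ to $x$, the value $\lambda_e(w)$ is first positive, then zero at most once, and then negative.

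Fix an arc $J$, and number the vertices outside $J$ anticlockwise, starting just after $J$. For each edge $e$ of $J$ there is a real number $t_e$ such that $\lambda_e$ is positive on the vertices numbered below $t_e$ and negative on those numbered above $t_e$. Let $t_-$ and $t_+$ be the least and greatest of the $t_e$. With at most two exceptions, every other arc $I$ of the partition lies below $t_-$, above $t_+$, or strictly between them. In the first two cases $J$ is monotone from $I$. In the third case, $J$ has edges $e,e'$ with $\lambda_e>0$ and $\lambda_{e'}<0$ throughout $I$, and we say that $J$ \emph{sweeps} $I$.

It remains to show that at most $B$ pairs of arcs sweep each other. Label the arcs cyclically by $\mathbb Z/B\mathbb Z$. If there are more than $B$ such pairs, then two of them have the same sum of labels. These correspond to parallel chords of a regular $B$-gon, so they can be written as $\{A_1,A_2\}$ and $\{A_3,A_4\}$ with $A_1,A_2,A_3,A_4$ distinct and in anticlockwise order. Choose edges $e_i$ of $A_i$, with midpoints $a_i$, such that
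\[
\lambda_{e_1}<0\text{ on }A_2,\qquad\lambda_{e_2}>0\text{ on }A_1,\qquad\lambda_{e_3}<0\text{ on }A_4,\qquad\lambda_{e_4}>0\text{ on }A_3 .
\]
The rays from $a_1$ to $a_2,a_3,a_4$ make increasing angles in $(0,\pi)$ with the direction of $e_1$. The first angle exceeds $\pi/2$, because $\lambda_{e_1}(a_2)<0$. So the convex quadrilateral $a_1a_2a_3a_4$ is acute at $a_1$. The rays from $a_2$ to $a_3,a_4,a_1$ make increasing angles in $(0,\pi)$ with the direction of $e_2$, and the last is less than $\pi/2$. So the quadrilateral is acute at $a_2$. In the same way it is acute at $a_3$ and $a_4$, which is impossible.
\end{proof}

\section{Finding rich circles via rigid motions}

The aim of this section is the following result.

\begin{proposition}\label{prop:circles}
There is an absolute constant $C$ with the following property. Let $K\ge2$ and $n\ge K^C$. Let $P$ be a convex $n$-gon, and let $G$ be a set of at least $n^2/K$ pairs of points of $P$ whose lengths lie in a set $U$ with $|U|\le Kn$. Then there are a pair $\{p,q\}\in G$ and two concentric circles, possibly equal, which pass through $p$ and $q$ respectively and each contain at least $n/K^C$ points of $P$.
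\end{proposition}

In the next two lemmas, $P$, $G$ and $U$ are as in the proposition, $J$ is an arc which is monotone from an arc $I$, and $I_0\subseteq I$. A \emph{triple} is a sequence $\bq=(q_1,q_2,q_3)$ of distinct vertices of $J$, in their order along $J$. A \emph{witness} for a pair of triples $(\bq,\bq')$ is a pair $(p,p')\in I_0^2$ such that
\begin{equation}\label{eq:witness}
|p-q_i|=|p'-q_i'|\quad\text{and}\quad\{p,q_i\},\{p',q_i'\}\in G\qquad(i=1,2,3).
\end{equation}
A point is determined by its distances to three non-collinear points, so each of $p,p'$ determines the other. We call $\bq$ and $\bq'$ \emph{congruent} if some isometry sends $q_i$ to $q_i'$ for every $i$. All triples are positively oriented, so this isometry is a \emph{rigid motion}, that is, a map $g(w)=\theta_gw+b_g$ with $\theta_g\in\T$ and $b_g\in\C$. In this case every witness has $p'=g(p)$.

\begin{lemma}\label{lem:linked}
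Let $L\ge2$ and $n\ge12L$. Suppose that $|U|\le Ln$, that $|I_0|\ge n/L$, and that each $p\in I_0$ is joined by $G$ to at least $n/L$ points of $J$. Then there is a set $\cT$ of $\lesssim n$ triples such that $\gtrsim n^2$ pairs in $\cT^2$ have $\gtrsim n$ witnesses each.
\end{lemma}

\begin{proof}
Put $M=16L^2$. Let $\cT$ be the set of triples in which $q_3$ is at most $M$ steps after $q_1$. Let $V$ be the set of vectors in $U^3$ whose entries are at most $M$ steps apart in the increasing enumeration of $U$. Then $|\cT|,|V|\lesssim n$.

Fix $p\in I_0$, list its neighbours in $J$ in order, and cut the list into at least $n/4L$ blocks of three. Different blocks span disjoint intervals of $J$. By monotonicity, their distances from $p$ span disjoint intervals of $U$. So at most $n/M+Ln/M\le n/8L$ blocks span more than $M$ steps in $J$ or in $U$.

Hence there are at least $n^2/8L^2$ pairs $(p,\bq)\in I_0\times\cT$ with $\{p,q_i\}\in G$ for all $i$ and $(|p-q_i|)_{i\le3}\in V$. By Cauchy--Schwarz, the pairs in $\cT^2$ have $\gtrsim n^4/|V|\gtrsim n^3$ witnesses in total. There are $\lesssim n^2$ such pairs, each with at most $n$ witnesses, and the lemma follows.
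\end{proof}

\begin{lemma}\label{lem:conic}
Suppose that $\bq$ and $\bq'$ are not congruent and have at least five witnesses. Then the first coordinates of these witnesses lie on a non-degenerate conic. Moreover, if $I_0$ lies on a non-degenerate conic, then for each $\bq$ there are at most four such $\bq'$.
\end{lemma}

\begin{proof}
Subtract the equation $|p-q_1|^2=|p'-q_1'|^2$ from the corresponding equations for $i=2,3$. Neither triple is collinear, so the two resulting linear equations say that $p'=Tp$ for an invertible affine map $T$ of $\R^2$, with linear part $A$ say. By construction, the polynomial
\[
\Phi(x):=|x-q_i|^2-|Tx-q_i'|^2
\]
does not depend on $i$. If $\Phi$ were identically zero, then $A$ would be orthogonal and $Tq_i=q_i'$, so the triples would be congruent. Thus $\Phi$ is a non-zero polynomial of degree at most two. It vanishes at the first coordinate of each witness, and so at five points with no three collinear. This proves the first claim.

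Now let $I_0$ lie on a non-degenerate conic $\gamma=\{\Psi=0\}$, where $\Psi$ has quadratic part $x^tQx$. Five points determine a conic, so $T\gamma=\gamma$ and $\Phi=\lambda\Psi$ with $\lambda\ne0$. Comparing quadratic parts gives
\begin{equation}\label{eq:gram}
A^tA=\mathrm{Id}-\lambda Q .
\end{equation}
In particular $A$ is not orthogonal. This rules out the case where $\gamma$ is a circle.

If $\gamma$ is a parabola, apply a similarity to make it $y=x^2$. Then $T$ has the form $(x,y)\mapsto(\alpha x+\beta,\ \alpha^2y+2\alpha\beta x+\beta^2)$. The second column of \eqref{eq:gram} gives $\alpha^4=1$ and $\beta=0$. So $A$ is orthogonal, and this case is also ruled out.

Otherwise we may take $\Psi=x^tQx-1$ with $\det Q\ne0$. The map $T$ fixes the centre of $\gamma$ and satisfies $A^tQA=Q$, so $\det A=\pm1$. Taking determinants in \eqref{eq:gram} gives $\lambda=\operatorname{tr}Q/\det Q$. Hence $A^tA$ depends only on $\gamma$, and any two possible maps $T$ differ by an isometry preserving $\gamma$. There are only four such isometries. Finally, $T$ and $\bq$ determine $\bq'$, because $|Tx-q_i'|=|x-q_i|$ for all $x\in\gamma$.
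\end{proof}

The next lemma is a variant of a theorem of Elekes \cite{El} on rich affine maps. Its proof is a simple form of the point--plane argument in \cite{PRRW}.

\begin{lemma}\label{lem:motions}
Let $P$ be a convex $n$-gon, where $n\ge L^C$ with $L\ge 2$ and $C$ a large absolute constant. Let $\cF$ be a set of at least $n/L$ rigid motions with distinct rotational parts $\theta_g$, each of which maps at least $n/L$ points of $P$ into $P$. Then there are $z_0,z\in\C$ such that $g(z_0)=z$ for $\gtrsim n$ motions $g\in\cF$.
\end{lemma}

\begin{proof}
We may assume that $|\cF|\le n$. Put $W_g=P\cap g^{-1}(P)$. By Cauchy--Schwarz, $\sum_{g,h}|W_g\cap W_h|\gtrsim n^3$. So $|W_g\cap W_h|\gtrsim n$ for $\gtrsim n^2$ pairs $(g,h)$, and for each of them $hg^{-1}$ maps $\gtrsim n$ points of $P$ into $P$.

A motion with this property accounts for $\gtrsim n^2$ quadruples $(a,b,a',b')\in P^4$ with $|a-b|=|a'-b'|\ne0$, and each quadruple determines the motion. There are $4E(P)\le3n^3$ such quadruples, and hence $\lesssim n$ such motions. By Cauchy--Schwarz, $hg^{-1}=h'g'^{-1}$ has $\gtrsim n^3$ solutions in $\cF^4$. This equation says that $\theta_g\theta_{h'}=\theta_{g'}\theta_h$ and
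\begin{equation}\label{eq:plane}
\theta_gb_h-\theta_hb_g-\theta_gb_{h'}+\theta_hb_{g'}=0 .
\end{equation}

For $\kappa\in\T$, let $V_\kappa$ be the set of pairs in $\cF^2$ whose rotational parts have product $\kappa$. Either member of such a pair determines the other, so $|V_\kappa|\le n$. Also $\sum_\kappa|V_\kappa|\le n^2$. Hence for some non-empty $V_\kappa$, equation \eqref{eq:plane} has $\gtrsim n|V_\kappa|$ solutions with $(g,h'),(g',h)\in V_\kappa$. This forces $|V_\kappa|\gtrsim n$, so there are $\gtrsim n^2$ solutions.

By Cauchy--Schwarz once more, two distinct pairs $(g_1',h_1),(g_2',h_2)\in V_\kappa$ have $\gtrsim n$ solutions $(g,h')$ in common. Subtracting the two instances of \eqref{eq:plane}, we find that
\[
(\theta_{h_1}-\theta_{h_2})\,b_g=(b_{h_1}-b_{h_2})\,\theta_g+\theta_{h_1}b_{g_1'}-\theta_{h_2}b_{g_2'}
\]
for $\gtrsim n$ motions $g$. Since $\theta_{h_1}\ne\theta_{h_2}$, this has the form $b_g=z-\theta_gz_0$, as required.
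\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:circles}]
Partition $P$ into $B=\lceil100K\rceil$ arcs, each with at most $2n/B$ vertices. At most $14n^2/B\le n^2/2K$ pairs of points lie within one arc or between an exceptional pair of arcs from Lemma \ref{lem:monotone}. So there are arcs $I$ and $J$, with $J$ monotone from $I$, which are joined by $\gtrsim n^2$ pairs of $G$. Choose a set $I_0\subseteq I$ of $\gtrsim n$ points, each with $\gtrsim n$ neighbours in $J$.

Apply Lemma \ref{lem:linked} with $L=K^{O(1)}$, and call the pairs of triples which it provides \emph{linked}. If some linked pair is not congruent, then by Lemma \ref{lem:conic} a non-degenerate conic $\gamma$ contains $\gtrsim n$ points of $I_0$. In that case we replace $I_0$ by $I_0\cap\gamma$ and apply Lemma \ref{lem:linked} afresh, with a larger $L=K^{O(1)}$. By the second part of Lemma \ref{lem:conic}, at most $4|\cT|\lesssim n$ of the new linked pairs are not congruent. In either case we obtain $\gtrsim n^2$ linked pairs which are congruent.

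Fix a triple $\bq$ which is linked and congruent to $\gtrsim n$ triples, and let $\cF$ be the set of motions taking $\bq$ to these triples. Each $g\in\cF$ has $\gtrsim n$ witnesses $(w,g(w))$. Since $g(q_2)-g(q_1)=\theta_g(q_2-q_1)$, Lemma \ref{lem:basic}(2) shows that each rotational part occurs at most twice in $\cF$. Discarding at most half of $\cF$, we make them distinct. Lemma \ref{lem:motions} then gives points $z_0,z$ and a set $\cF'\subseteq\cF$ of $\gtrsim n$ motions of the form
\[
g(w)=z+\theta_g(w-z_0).
\]

By pigeonholing, there is a point $w\ne z_0$ such that $(w,g(w))$ is a witness for $\gtrsim n$ motions $g\in\cF'$. Choose $i$ with $q_i\ne z_0$. As $g$ ranges over these motions, the points $g(w)\in P$ are distinct and lie on a circle centred at $z$. The same is true of the points $g(q_i)$. Finally, $\{g(w),g(q_i)\}\in G$ by \eqref{eq:witness}.
\end{proof}

\section{Applying the weak polynomial Freiman--Ruzsa theorem and the subspace theorem}

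The \emph{rank} of a group $\Gamma\le\C^*$ is the dimension of $\Gamma\otimes\mathbb Q$. As in \cite{BRW}, we rely on the following two theorems. The first is the weak polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT}, in the form given in \cite[Lemma 6.2]{HMS}. The second is the version of the subspace theorem due to Evertse, Schlickewei and Schmidt \cite{ESS}.

\begin{theorem}\label{thm:pfr}
Let $K\ge2$, and let $A\subset\C^*$ be a finite set with $|AA|\le K|A|$. Then some subgroup of $\C^*$ of rank $O(\log K)$ contains at least $|A|/K^{O(1)}$ elements of $A$.
\end{theorem}

\begin{theorem}\label{thm:ess}
Let $a_1,\dots,a_k\in\C^*$, and let $\Gamma\le\C^*$ have rank $r$. Then the equation $a_1x_1+\dots+a_kx_k=1$ has at most $\exp((6k)^{3k}(kr+1))$ solutions in $\Gamma^k$ for which no non-empty subsum vanishes.
\end{theorem}

We also need two standard facts about finite subsets of an abelian group \cite{TV}. By the Pl\"unnecke--Ruzsa inequality, $|A/A|\le K|A|$ implies $|AA|\le K^2|A|$. By the Balog--Szemer\'edi--Gowers theorem, if $|X|,|Y|,|Z|\le Ln$ and $xy\in Z$ for at least $n^2/L$ pairs $(x,y)\in X\times Y$, then some $X'\subseteq X$ has $|X'|\gtrsim n$ and $|X'X'|\lesssim|X'|$.

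A \emph{type} is a multiset $\tau=\{a,b\}$ of two positive reals. For $x\in\T$, put
\[
\Delta_\tau(x):=a^2+b^2-ab(x+x^{-1}).
\]
The squared distance between $z+av$ and $z+bw$, where $v,w\in\T$, is $\Delta_\tau(v/w)$. The map $\Delta_\tau$ is at most two-to-one.

\begin{lemma}\label{lem:unit}
Let $\tau\ne\tau'$ be types, and let $\Gamma\le\C^*$ have rank $r$. Then $\Delta_\tau(x)=\Delta_{\tau'}(y)$ has at most $e^{O(r+1)}$ solutions with $x,y\in\Gamma\cap\T$.
\end{lemma}

\begin{proof}
Let $\tau=\{a,b\}$ and $\tau'=\{a',b'\}$. The equation reads
\[
\alpha x+\alpha x^{-1}-\beta y-\beta y^{-1}=\delta,
\]
where $\alpha=ab$, $\beta=a'b'$ and $\delta=a^2+b^2-a'^2-b'^2$. Since $\tau\ne\tau'$, either $\delta\ne0$ or $\alpha\ne\beta$. Each of $x,y$ determines the other up to two choices.

Suppose that $\delta\ne0$. Given a solution, choose a minimal set of terms on the left whose sum is $\delta$. It has no vanishing subsum, so Theorem \ref{thm:ess} leaves $e^{O(r+1)}$ possibilities for these terms. Any one term determines $x$ or $y$.

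Suppose that $\delta=0$, so that $\alpha\ne\beta$. Multiplying by $x/\alpha$ and rearranging gives
\[
-x^2+\frac\beta\alpha\,xy+\frac\beta\alpha\,xy^{-1}=1 .
\]
Choose a minimal set of terms with sum $1$. Neither of the last two terms equals $1$, since both have modulus $\beta/\alpha$. Their sum is not $1$ either, since $x\ne0$. So the chosen set contains $-x^2$, and Theorem \ref{thm:ess} leaves $e^{O(r+1)}$ possibilities for $x$.
\end{proof}

The following consequence makes no assumption of convexity.

\begin{proposition}\label{prop:count}
There is an absolute constant $C$ with the following property. Let $K\ge2$ and $n\ge K^C$, and let $P$ be a set of $n$ points with $D:=D(P)\le Kn$. Suppose that a circle centred at $z$ contains at least $n/K$ points of $P$. If $s$ is the number of circles centred at $z$ which meet $P$, then
\[
D\ge\frac{(s+1)n}4-K^C .
\]
\end{proposition}

\begin{proof}
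Take $z=0$. Write the part of $P$ on the $i$-th circle as $r_iS_i$, where $r_i>0$ and $S_i\subset\T$, with $|S_1|\ge n/K$. Define
\[
\cD_{ij}:=\Delta_{\{r_i,r_j\}}(S_i/S_j).
\]
Every element of $\cD_{ij}$ is zero or a squared distance of $P$. Therefore
\begin{equation}\label{eq:sizes}
\max(|S_i|,|S_j|)\le|S_i/S_j|\le2|\cD_{ij}|\le2D+2 .
\end{equation}
In particular $|S_1/S_1|\lesssim|S_1|$, and so $|S_1S_1|\lesssim|S_1|$. By Theorem \ref{thm:pfr}, there is a group $\Gamma$ of rank $O(\log K)$ such that $S':=S_1\cap\Gamma$ has $\gtrsim n$ elements.

Elements $v\in S_i$ from different cosets of $\Gamma$ give disjoint subsets $v/S'$ of $S_i/S_1$. By \eqref{eq:sizes}, each $S_i$ therefore meets $\lesssim1$ cosets of $\Gamma$, and so does each $S_i/S_j$. Any two cosets lie in a common group of rank $O(\log K)$. Applying Lemma \ref{lem:unit} to each of these groups, we obtain $M\lesssim1$ such that
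\[
|\cD_{ij}\cap\cD_{kl}|\le M\qquad\text{whenever }\{i,j\}\ne\{k,l\}.
\]

Each set $\cD_{1j}$ has at least $n/2K$ elements. If $s\ge s_0:=\lceil8K^2\rceil$, then $s_0$ of these sets have a union of size at least $4Kn-s_0^2M>D+1$, which is impossible. So $s\lesssim1$. Using \eqref{eq:sizes} again, we conclude that
\[
D+1\ \ge\ \sum_{i\le j}\frac{|S_i|+|S_j|}4-s^4M\ \ge\ \frac{(s+1)(n-1)}4-s^4M,
\]
which proves the proposition.
\end{proof}

For Theorem \ref{thm:energy} we need a version which counts coincidences with multiplicity.

\begin{lemma}\label{lem:cross}
There is an absolute constant $c_1>0$ such that, for any types $\tau\ne\tau'$ and any sets $S_1,\dots,S_4\subset\T$ of size at most $n$, the equation
\[
\Delta_\tau(v_1/v_2)=\Delta_{\tau'}(v_3/v_4),\qquad v_i\in S_i,
\]
has $O(n^{3-c_1})$ solutions.
\end{lemma}

\begin{proof}
Suppose that there are at least $n^3/L$ solutions, where $L\ge2$. It is enough to show that $n\le L^{O(1)}$. Let $\rho(x)$ and $\rho'(y)$ count the representations $x=v_1/v_2$ and $y=v_3/v_4$. Both functions are bounded by $n$ and have sum at most $n^2$.

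The number of solutions is $\sum\rho(x)\rho'(y)$, taken over the pairs with $\Delta_\tau(x)=\Delta_{\tau'}(y)$. The pairs with $\rho(x)<n/8L$ or $\rho'(y)<n/8L$ contribute at most $n^3/2L$. So at least $n/2L$ pairs have $\rho(x),\rho'(y)\ge n/8L$. Keeping at least a quarter of them, we may assume that no $x$ and no $y$ is repeated.

Let $X$ be the set of first coordinates of these pairs, so that $n\lesssim|X|\le8Ln$. There are $\gtrsim n^2$ pairs $(x,v_2)\in X\times S_2$ with $xv_2\in S_1$. By the Balog--Szemer\'edi--Gowers theorem and Theorem \ref{thm:pfr}, a group $\Gamma_1$ of rank $O(\log L)$ contains $\gtrsim n$ elements of $X$. Keep only the corresponding pairs, and repeat the argument for their second coordinates to get a group $\Gamma_2$. We are left with $\gtrsim n$ solutions of $\Delta_\tau(x)=\Delta_{\tau'}(y)$ in the group $\Gamma_1\Gamma_2$, which has rank $O(\log L)$. Lemma \ref{lem:unit} now gives $n\le L^{O(1)}$.
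\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $P_0\subseteq P$ be in convex position with $|P_0|\ge n^{1-c}$. Then $D(P_0)\le n^{2c}|P_0|$. If $c$ is small enough, Proposition \ref{prop:circles} applies to the set of all pairs from $P_0$, with $K=n^{2c}$. It gives a circle, with centre $z$ say, which contains $n^{1-O(c)}$ points of $P$.

Let $s$ be the number of circles centred at $z$ which meet $P$. Proposition \ref{prop:count}, applied with $K=n^{O(c)}$, gives
\[
\frac{(s+1)n}4\le D+n^{O(c)}<D+\frac n4
\]
when $c$ is small enough. Hence $s<4D/n$. One of the $s$ circles therefore contains at least $(n-1)/s\ge n^2/8D$ points of $P$. A second application of Proposition \ref{prop:count}, now with $K=8(1+D/n)$, gives \eqref{eq:main}.
\end{proof}

\section{Classifying the extremal polygons}

\begin{proof}[Proof of Theorem \ref{thm:few}]
If $C$ is large enough, then \eqref{eq:main} forces $s=1$. If the centre $z$ were a vertex of $P$, the other vertices would lie in an open semicircle, and the first of them would be at $n-2$ different distances from the rest. This is too many, so we may assume that $P\subset\T$.

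The set $H=P/P$ satisfies $|H|\le2D(P)+1<3n/2$. We recall the standard proof that it is a group. If $x=a/b$ with $a,b\in P$, then $P/a$ and $P/b$ are subsets of $H$, so they have more than $n/2$ elements in common. Thus $|P\cap xP|>n/2$ for every $x\in H$. It follows that $xP$ meets $yP$ for all $x,y\in H$, so that $x/y\in H$.

Hence $P$ lies in a coset of a finite subgroup $H\le\T$, which is a regular $|H|$-gon. Since $P/P=H$, we have $D(P)=\lfloor|H|/2\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Let $P$ be a convex $n$-gon with $E(P)\ge E(R_n)$. We show that $P$ is regular if $n$ is large. Below, $o(\cdot)$ refers to $n\to\infty$ and is uniform in $P$.

\smallskip
\noindent\textbf{Step 1: almost all vertices lie on one circle.}
Let $C$ be the constant from Proposition \ref{prop:circles}, and put $K=n^\varepsilon$, where $\varepsilon>0$ is small in terms of $C$ and $c_1$. Call a circle \emph{rich} if it contains at least $n/K^C$ points of $P$. Two circles share at most two points. So there are $O(K^C)$ rich circles, and $O(K^{2C})$ points lie on more than one of them.

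Call a pair of points \emph{structured} if each of the two lies on exactly one rich circle, and these circles are concentric or equal. The \emph{type} of the pair consists of the two radii. Let $f_\tau(u)$ count the structured pairs of type $\tau$ and length $u$, and let $f_*(u)$ count the unstructured pairs of length $u$.

The set $U=\{u:f(u)\ge n/K\}$ has at most $Kn$ elements. By Proposition \ref{prop:circles}, at most $n^2/K+O(K^{2C}n)\ll n^2/K$ unstructured pairs have length in $U$. By Lemma \ref{lem:basic}(3),
\[
\sum_uf_*(u)^2\ \ll\ \frac nK\cdot n^2+n\log n\cdot\frac{n^2}K\ =\ o(n^3).
\]
Applying Lemma \ref{lem:cross} to each choice of four rich circles gives
\[
\sum_{\tau\ne\tau'}\sum_uf_\tau(u)f_{\tau'}(u)\ll K^{4C}n^{3-c_1}=o(n^3).
\]
Since $f=f_*+\sum_\tau f_\tau$, these estimates and the triangle inequality in $\ell^2$ show that
\begin{equation}\label{eq:diag}
\sum_\tau\sum_uf_\tau(u)^2\ge\Big(\frac12-o(1)\Big)n^3 .
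\end{equation}

Give a structured pair of type $\tau$ and length $u$ the \emph{weight} $f_\tau(u)$. A point belongs to at most two such pairs, because the point and the type determine a circle, not centred at the point, on which its partner lies. So every weight is at most $n$. The left side of \eqref{eq:diag} is the sum of all the weights. Hence all but $o(n^2)$ pairs are structured and have weight $(1-o(1))n$. Call these pairs \emph{heavy}.

Some point $p$ belongs to $(1-o(1))n$ heavy pairs. Let $z$ be the centre of its rich circle, and let $n_r$ be the number of points of $P$ at distance $r$ from $z$. Only $o(n)$ points can belong to structured pairs with a centre other than $z$. Therefore
\[
f_{\{r,r\}}(u)\le n_r+o(n),\qquad f_{\{r,r'\}}(u)\le2\min(n_r,n_{r'})+o(n)\quad(r\ne r').
\]
Consider a heavy pair containing $p$. If it had type $\{r,r'\}$ with $r\ne r'$, then $n_r$ and $n_{r'}$ would both be $(\frac12+o(1))n$. The $\gg n^2$ pairs on the circle of radius $r$ would then fail to be heavy, a contradiction. So the pair has type $\{r,r\}$, and $n_r=(1-o(1))n$.

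\smallskip
\noindent\textbf{Step 2: all vertices lie on this circle.}
Apply a similarity so that the circle is $\T$. Put $S=P\cap\T$, $m=|S|$ and $t=n-m=o(n)$. Write $f=f_0+f_1+f_2$, where $f_j$ counts the pairs with exactly $j$ points outside $S$. A point other than $0$ is at a given distance from at most two points of $S$. Together with Lemma \ref{lem:basic}(1), this gives
\begin{equation}\label{eq:small}
\sum_u(f_1(u)+f_2(u))^2\ll t^2n\qquad\text{if }0\notin P.
\end{equation}
If $0\in P$, the same bound holds with an extra term $O(n^2)$. In either case it follows that $\sum f_0(u)^2\ge(\frac12-o(1))n^3$.

Let $\rho(x)=|S\cap xS|$. Every chord $\{a,b\}$ of $S$ satisfies
\begin{equation}\label{eq:chord}
f_0(|a-b|)\le\rho(a/b)\le m,
\end{equation}
and $\sum f_0(u)^2$ is the sum of the left side over all chords. So all but $o(n^2)$ chords have their ratio in the set
\[
H:=\{x\in\T:\rho(x)\ge0.9m\},
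\]
which is closed under inversion.

If $0\in P$, then $S$ lies in an open semicircle. With its points $a_1,\dots,a_m$ listed in order, we have $\rho(a_j/a_i)\le m-(j-i)$ for $i<j$. Indeed, any other pair with this ratio has its first point before $a_i$ or its second point after $a_j$. Then $\gg n^2$ chords have ratio outside $H$. So $0\notin P$.

Choose $a_0\in S$ such that all but $o(n)$ points of $S$ lie in $a_0H$. Then $|H|\ge(1-o(1))m$. Every $x\in HH$ has $\rho(x)\ge0.8m$, and $\sum_x\rho(x)=m^2$. So $|HH|\le1.25m\le2|H|$. By Theorem \ref{thm:pfr}, a group of rank $O(1)$ contains a subset $H'\subseteq H$ with $|H'|\gg|H|$. The set $H$ meets at most $|HH'|/|H'|=O(1)$ cosets of this group, so $H$ itself lies in a group $\Gamma$ of rank $O(1)$.

Fix $q\in P\setminus S$, and write $q=r\omega$ with $\omega\in\T$ and $r>0$, $r\ne1$. We count the choices of a point $a\in S$ and a chord of $S$ of length $|q-a|$.
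\begin{itemize}
\item Those with $a\notin a_0H$ number at most $o(n)\cdot m$, by \eqref{eq:chord}.
\item Those whose chord has ratio outside $H$ number at most $2\cdot o(n^2)$.
\item In the remaining case, $\Delta_{\{1,r\}}(a/\omega)=\Delta_{\{1,1\}}(y)$ for some $y\in H$. Both $a/\omega$ and $y$ lie in the group generated by $\Gamma$ and $a_0/\omega$. By Lemma \ref{lem:unit} there are $O(1)$ such points $a$, and hence $O(n)$ choices.
\end{itemize}
Summing over $q$ gives $\sum f_0(u)f_1(u)=o(tn^2)$. Also $\sum f_0(u)f_2(u)\le mt^2$ and $\sum f_0(u)^2\le m^3/2$. Combining these bounds with \eqref{eq:small}, we obtain
\[
E(P)\le\frac{(n-t)^3}2+o(tn^2)=\frac{n^3}2-\Big(\frac32-o(1)\Big)tn^2 .
\]
By \eqref{eq:reg}, $E(R_n)\ge n^3/2-3n^2/4$. So $t=0$.

\smallskip
\noindent\textbf{Step 3: the polygon is regular.}
Now $P=S$. Let $\Lambda=\{x\in\T:xP=P\}$ and $h=|\Lambda|$, so that $P$ is a union of cosets of the finite group $\Lambda$. If $P$ is a single coset, then it is regular. Otherwise $1\le h\le n/2$. For $x\notin\Lambda$, the set $P\cap xP$ is a proper subset of $P$ and a union of cosets, so $\rho(x)\le n-h$. Exactly $n(n-h)/2$ chords have ratio outside $\Lambda$. Summing \eqref{eq:chord} over all chords gives
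\[
E(P)\le n\binom n2-\frac{nh(n-h)}2\le n\binom n2-\frac{n(n-1)}2<E(R_n).
\]
This contradiction completes the proof.
\end{proof}

\section{Constructions showing sharpness}\label{sec:constr}

\begin{construction}
For all $s\ge1$ and $m\ge3$ there is a set of $n=sm$ points, $m$ on each of $s$ concentric circles, which determines at most $(s+1)n/4+\binom{s+1}2$ distances.
\end{construction}

\begin{proof}
Take the points $je^{2\pi ik/m}$ with $1\le j\le s$ and $0\le k<m$. Each of the $\binom{s+1}2$ types contributes at most $m/2+1$ distances.
\end{proof}

For fixed $s$ and large $m$, this set satisfies the hypotheses of Theorem \ref{thm:main}. Any other circle contains at most $2s$ of its points, so $s$ circles are needed to cover it. The main term in \eqref{eq:main} therefore cannot be improved. The next example does the same for Theorem \ref{thm:few}.

\begin{construction}
For every $n\ge7$ there is a convex $n$-gon which is not inscribed in a circle and determines at most $3(n+1)/4$ distances.
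\end{construction}

\begin{proof}
Let $m=\lceil n/2\rceil$. Take a regular $2m$-gon inscribed in $\T$, and multiply every second vertex by $1+\varepsilon$. For small $\varepsilon>0$ the result is in convex position. Each of the two circles contributes at most $\lfloor m/2\rfloor$ distances, and the pairs between them contribute at most $\lceil m/2\rceil$. The total is at most $3m/2$. If $n$ is odd, delete one vertex.
\end{proof}

\section*{AI involvement and sources of the ideas}

This paper was written by an AI system and has not been refereed.

The strategy of Section 4 is taken from Bhowmick, Roche-Newton and Warren \cite{BRW}: encode the geometry by ratios of directions, pass to a group of low rank, and count solutions of a linear equation in that group. In sum-product theory this combination goes back to Chang \cite{Ch}, and it was developed in \cite{Mu,HMS}. Incidence bounds could replace it in Lemma \ref{lem:cross}, but the bound $K^{O(1)}$ which it provides is the source of the additive error terms in Theorems \ref{thm:main} and \ref{thm:few}.

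Pigeonholing on consecutive elements, as in Lemma \ref{lem:linked}, is an idea of Solymosi \cite{So}, and an argument of this kind was applied to angles in convex polygons in \cite{KPR}. Quadrilaterals with four acute angles are a familiar obstruction in work on unit distances in convex polygons; see \cite{Fu}. Mansfield and Passant \cite{MP} passed from rich rigid motions to rich lines and circles in their study of sets with few triangles.

\begin{thebibliography}{99}

\bibitem{Al} E. Altman, \emph{On a problem of P. Erd\H{o}s}, Amer. Math. Monthly 70 (1963), 148--157.

\bibitem{BRW} K. Bhowmick, O. Roche-Newton and A. Warren, \emph{Point sets determining few angles are almost contained in a line or circle}, arXiv:2609.15270.

\bibitem{Bl} T. F. Bloom, \emph{Erd\H{o}s problems}, \texttt{www.erdosproblems.com}.

\bibitem{Ch} M.-C. Chang, \emph{Some consequences of the polynomial Freiman--Ruzsa conjecture}, C. R. Math. Acad. Sci. Paris 347 (2009), 583--588.

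\bibitem{El} G. Elekes, \emph{On linear combinatorics I}, Combinatorica 17 (1997), 447--458.

\bibitem{Er} P. Erd\H{o}s, \emph{On sets of distances of $n$ points}, Amer. Math. Monthly 53 (1946), 248--250.

\bibitem{EF1} P. Erd\H{o}s and P. Fishburn, \emph{Multiplicities of interpoint distances in finite planar sets}, Discrete Appl. Math. 60 (1995), 141--147.

\bibitem{EF2} P. Erd\H{o}s and P. Fishburn, \emph{Convex nonagons with five intervertex distances}, Geom. Dedicata 60 (1996), 317--332.

\bibitem{EFPR} P. Erd\H{o}s, Z. F\"uredi, J. Pach and I. Z. Ruzsa, \emph{The grid revisited}, Discrete Math. 111 (1993), 189--196.

\bibitem{ESS} J.-H. Evertse, H. P. Schlickewei and W. M. Schmidt, \emph{Linear equations in variables which lie in a multiplicative group}, Ann. of Math. 155 (2002), 807--836.

\bibitem{Fi} P. Fishburn, \emph{Convex polygons with few intervertex distances}, Comput. Geom. 5 (1995), 65--93.

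\bibitem{Fu} Z. F\"uredi, \emph{The maximum number of unit distances in a convex $n$-gon}, J. Combin. Theory Ser. A 55 (1990), 316--320.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. 201 (2025), 515--549.

\bibitem{HMS} J. Harrison, A. Mudgal and H. Schmidt, \emph{Uniform sum-product phenomenon for algebraic groups and Bremner's conjecture}, arXiv:2603.06483.

\bibitem{KPR} S. V. Konyagin, J. Passant and M. Rudnev, \emph{On distinct angles in the plane}, preprint (2024).

\bibitem{LT} H. Lefmann and T. Thiele, \emph{Point sets with distinct distances}, Combinatorica 15 (1995), 379--408.

\bibitem{MP} S. Mansfield and J. Passant, \emph{A structural theorem for sets with few triangles}, Combinatorica 44 (2024).

\bibitem{Mu} A. Mudgal, \emph{An Elekes--R\'onyai theorem for sets with few products}, Int. Math. Res. Not. IMRN (2024).

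\bibitem{PZ} J. Pach and F. de Zeeuw, \emph{Distinct distances on algebraic curves in the plane}, Combin. Probab. Comput. 26 (2017), 99--117.

\bibitem{PRRW} G. Petridis, O. Roche-Newton, M. Rudnev and A. Warren, \emph{An energy bound in the affine group}, Int. Math. Res. Not. IMRN (2022).

\bibitem{SZZ} A. Sheffer, J. Zahl and F. de Zeeuw, \emph{Few distinct distances implies no heavy lines or circles}, Combinatorica 36 (2016), 349--364.

\bibitem{So} J. Solymosi, \emph{On the number of sums and products}, Bull. London Math. Soc. 37 (2005), 491--494.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
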